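\documentclass[11pt]{article}
\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amsthm,amsfonts,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}

\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cell}{\operatorname{cell}}
\newcommand{\link}{\operatorname{link}}
\newcommand{\rem}{\operatorname{rem}}

\title{Optimal Range Counting in Streams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper determines the space needed for approximate orthogonal range counting in a stream, in every fixed dimension.
A sketch for this task reads $n$ points in $d$ dimensions and estimates, to within $\eps n$, how many of them lie in an axis-parallel query box.
For $d=1$ this is the quantile problem, which Karnin, Lang and Liberty settled using compactors of geometrically varying capacities.
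For $d\ge 2$, the best streaming bound known to us stores $O(\eps^{-1}\log^{d-1/2}(1/\eps))$ points.
We obtain a sketch of $O(\eps^{-1}\log^{d-3/2}(1/\eps))$ words and a matching lower bound of $\Omega(\eps^{-1}\log^{d-1/2}(1/\eps))$ bits on grids of side polynomial in $1/\eps$.
To answer all boxes at once, $O(\eps^{-1}\log^{d-1}(1/\eps))$ words suffice, which is optimal in the plane.
The sketch records the noise of its own compactions, and the varying capacities make this record affordable.
The lower bound also determines the $L_2$ metric entropy of $d$-dimensional distribution functions.
By a known duality, it proves the conjectured order $\eps^{-2}\log^{2d-1}(1/\eps)$ of the small ball exponent of the Brownian sheet.
\end{abstract}

\section{Introduction}
Fix a dimension $d\ge2$, and let $p_1,\ldots,p_n$ be points whose coordinates come from ordered universes.
The rank $R(q)$ of a query $q$ is the number of points that are at most $q$ in every coordinate.
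The number of points in a box is a signed sum of $2^d$ ranks, so it is enough to estimate ranks.
Two guarantees are of interest.

\begin{definition}[Single query problem]
Read the points once, in any order, and keep a sketch that defines estimates $\tilde R$.
For each fixed $q$, the bound $|\tilde R(q)-R(q)|\le\eps n$ must hold with probability at least $1-\delta$.
\end{definition}

\begin{definition}[All queries problem]
In the same setting, the bound must hold for every $q$ together, with probability at least $1-\delta$.
\end{definition}

\subsection{Related Work}
In one dimension, Karnin, Lang and Liberty \cite{KLL} solve the single query problem in $O(1/\eps)$ words for constant $\delta$.
Their sketch is a chain of compactors, each of which halves its input at random, as in \cite{ACHPWY}.
They observe that the errors of the light compactors decay geometrically, so their capacities can decay geometrically as well.
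We refer to this sketch as KLL.

Range counting in higher dimensional streams was studied in \cite{BCEG,HSST,STZ}.
The strongest results apply merge-and-reduce to low discrepancy colorings.
Agarwal et al.\ \cite{ACHPWY} store $O(\eps^{-1}\log^{2d+3/2}(1/\eps))$ points.
Karnin and Liberty \cite{KL} extend KLL to general discrepancy bounds.
Combined with Nikolov's bound for boxes \cite{Nik}, their method stores $O(\eps^{-1}\log^{d-1/2}(1/\eps))$ points for a single query, and a factor $\log^2\log(1/\eps)$ more for all queries.
The discrepancy of $m$ points with respect to boxes can be $\Omega(\log^{d-1}m)$ \cite{MNT}, which limits this route.
Streams with deletions pose a different problem; see \cite{BKMNS} for the one dimensional case.

\paragraph{Model:}
Our algorithm only compares coordinates.
A word holds one coordinate or $O(\log(n/\eps))$ bits.
The stream is fixed in advance and its length is unknown.
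Hidden constants may depend on $d$.

\paragraph{Lower bounds:}
Wei and Yi \cite{WY} settled the \emph{static} all queries problem in the plane.
For $n$ points on an $n\times n$ grid it takes $\Theta(\eps^{-1}(\log^2(1/\eps)+\log n))$ bits.

The single query problem is related to the class $\mathcal F_d$ of distribution functions on $[0,1]^d$.
Blei, Gao and Li \cite{BGL} showed that its $L_2$ metric entropy is $O(\eps^{-1}\log^{d-1/2}(1/\eps))$, and that this is tight for $d=2$.
They connected the case $d\ge3$ to the small ball problem for the Brownian sheet $W$, which asks for the order of
\[
\psi(\eps)=-\ln\Pr\Big[\sup_{t\in[0,1]^d}|W(t)|\le\eps\Big].
\]
The upper bound $\psi(\eps)=O(\eps^{-2}\log^{2d-1}(1/\eps))$ is proved in \cite{DKLL}, and has been conjectured to be tight.
Talagrand \cite{Tal} settled the case $d=2$.
For $d\ge3$, the best lower bounds we know of have the exponent $2d-2+\eta$ in place of $2d-1$, for a small $\eta=\eta(d)>0$ \cite{BL,BLV}.

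\subsection{Main Contribution}
A compaction pairs up its points, discards a random member of each pair and doubles the weight of the other.
Label a discarded point $+1$ and a surviving point $-1$.
The rank lost in the compaction is then the weight times the sum of the labels below the query.
On the line, sorting makes this sum tiny. In higher dimensions no pairing does that.

We therefore pair the points arbitrarily and \emph{record} approximate label sums in a side structure, called a ledger.
A ledger is a range tree with counters.
Naming a point takes a word, but a counter takes only $O(1)$ bits on average, and this difference is the source of our savings.
The storage format combines the compact range trees of Chazelle \cite{Cha} with sampled points that carry local ranks, as in \cite{HWYL}.

The difficulty is that ledgers must be merged, although their trees split space at unrelated places.
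We give a merge that loses only a constant factor, independent of how many ledgers it combines.
This loss is still paid at every tier of merge-and-reduce, which would normally be fatal.
Here the idea of KLL takes over.
A compactor whose ledger is merged many times lies far below the top of the chain.
It has a geometric surplus of accuracy and of space, and the surplus covers the loss.

The lower bound also uses a chain of random splits.
We take $m$ random points and reveal their first coordinates one digit at a time.
Each digit contributes to a separate family of orthogonal coefficients of the rank function, in the spirit of Roth \cite{Roth}.
A short sketch knows little about most digits, so it misses a constant fraction of the energy in most families.

\begin{table}[h]
\centering
{\small
\begin{tabular}{|l|c|c|}\hline
 & Single query & All queries\\\hline
Agarwal et al.\ \cite{ACHPWY} & $\eps^{-1}L^{2d+3/2}$ & $\eps^{-1}L^{2d+3/2}$\\\hline
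Karnin--Liberty \cite{KL} with \cite{Nik} & $\eps^{-1}L^{d-1/2}$ & $\eps^{-1}L^{d-1/2}\log^2L$\\\hline
Upper bound [this paper] & $\eps^{-1}L^{d-3/2}$ & $\eps^{-1}L^{d-1}$\\\hline
Lower bound, $d=2$ \cite{WY} & & $\eps^{-1}L$\\\hline
Lower bound [this paper] & $\eps^{-1}L^{d-3/2}$ & $\eps^{-1}L^{d-3/2}$\\\hline
\end{tabular}}
\caption{Space in words, up to constants, for constant $\delta$ and $L=\log(1/\eps)$.
The upper bounds hold for every universe. The lower bounds are for words of $\Theta(L)$ bits and apply even to static data structures.}
\end{table}

\section{Algorithm and Analysis}\label{sec:alg}
Let $k$ be a sufficiently large power of two, and from now on let $L=\log_2k$.
Fix any constant $c\ge1$, on which hidden constants may also depend.
An event holds \emph{with high probability} if it fails with probability at most $k^{-c'}$, where $c'$ is a constant as large as we need.
Equal coordinates are ordered by arrival time, so we may treat all coordinates on an axis as distinct.

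We use Hoeffding's inequality in the following form.
If $X_i$ are independent, have mean zero and satisfy $|X_i|\le a_i$, then $\Pr[|\sum X_i|>z]\le2\exp(-z^2/(2\sum a_i^2))$.

A \emph{batch} is a set of points arranged in pairs.
An independent fair coin for each pair labels one of its points $+1$ and the other $-1$.
Write $\sigma(Y)$ for the sum of the labels in a set $Y$, and $\sigma(q)$ for the sum over all labelled points that are at most $q$.
The next lemma is proved in Section~\ref{sec:ledger}.

\begin{lemma}[Ledger]\label{lem:ledger}
There is a streaming data structure with the following properties.
Suppose it has received $T\ge1$ batches of $s$ points each, where $sT\le k^2$ and the points are fixed before the coins are tossed.
Then it uses $O(sT^{1/10}+L^2)$ words.
For each $q$ it gives an estimate $\tilde\sigma(q)$ such that, for all $\lambda\ge1$,
\[
\Pr\left[|\tilde\sigma(q)-\sigma(q)|>C\lambda\,T^{11/20}L^{d-3/2}\right]\le e^{-\lambda^2}+k^{-c-1},
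\]
where $C$ is a constant.
\end{lemma}

Assume for now that we know a power of two $N\ge n$.
If $N\le k$, store the whole stream at depth $0$ with unit weights.
Otherwise the sketch has depths $j=0,\ldots,J$, where $J=\min\{L,\log_2(N/k)\}$, and points at depth $j$ have weight
\[
w_j=\frac{N}{k2^j}.
\]
A sampler picks one uniform point from each complete block of $w_J$ consecutive stream points and passes it to depth $J$.
Depth $j\ge1$ has a buffer of capacity
\[
k_j=2\lceil k2^{-j/4}\rceil
\]
and a ledger.
When the buffer is full, its points are paired in order of arrival, labelled, and sent to the ledger as a batch.
The points labelled $-1$ move to depth $j-1$, and the buffer is emptied.
Depth $0$ keeps everything it receives.

Let $S(q)$ be the total weight of the buffered points, at all depths, that are at most $q$.
Let $\tilde\sigma_j$ be the estimate of the ledger at depth $j$.
The sketch answers
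\[
\tilde R(q)=S(q)+\sum_{j=1}^Jw_j\,\tilde\sigma_j(q).
\]

\begin{theorem}\label{thm:known}
Given $N$, this sketch uses $O(k)$ words. For a constant $C'$, every $q$ and every $\lambda\ge1$,
\[
\Pr\left[|\tilde R(q)-R(q)|>C'\lambda L^{d-3/2}N/k\right]\le e^{-\lambda^2}+k^{-c}.
\]
The same bound holds conditionally on the output of the sampler if $R$ is replaced by the weighted rank $R_0$ in that output.
\end{theorem}
\begin{proof}
Depth $j$ receives at most $k2^j\le k^2$ points, so its ledger receives $T_j\le2^{5j/4}$ batches.
By Lemma~\ref{lem:ledger}, depth $j$ takes $O(k2^{-j/8}+L^2)$ words. These bounds sum to $O(k)$.

A compaction at depth $j$ lowers the weighted rank of $q$ by exactly $w_j$ times the label sum of its batch below $q$.
Writing $\sigma_j$ for the true label sums at depth $j$, we get
\[
\tilde R(q)-R_0(q)=\sum_{j=1}^J w_j\big(\tilde\sigma_j(q)-\sigma_j(q)\big).
\]
The points that reach depth $j$ are determined by the sampler and the deeper compactors.
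Condition on these points and apply Lemma~\ref{lem:ledger} with $\lambda\sqrt{j+1}$ in place of $\lambda$.
Except with probability $e^{-(j+1)\lambda^2}+k^{-c-1}$, the $j$th term has absolute value at most
\[
C\lambda\sqrt{j+1}\cdot2^{-5j/16}\cdot L^{d-3/2}N/k.
\]
These bounds sum to $O(\lambda L^{d-3/2}N/k)$, and the failure probabilities sum to at most $0.6e^{-\lambda^2}+k^{-c}$.

If $w_J=1$ the sampler makes no error.
Otherwise $w_J=N/k^2$ and there are at most $k^2$ blocks.
By Hoeffding's inequality, $|R_0(q)-R(q)|\le4\lambda N/k+w_J$ except with probability $2e^{-8\lambda^2}\le0.4e^{-\lambda^2}$.
The term $w_J$ accounts for the incomplete last block.
\end{proof}

\section{Building and Merging Ledgers}\label{sec:ledger}
This section proves Lemma~\ref{lem:ledger}. Set
\[
u=L^{d-2},\qquad K=(4d)^d,\qquad F=K^{10}.
\]
A ledger is a collection of \emph{indexes}.
Each batch becomes an index of tier $0$.
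Whenever there are $F$ indexes of tier $t$, they are merged into one of tier $t+1$.
Thus an index of tier $t$ summarizes $sF^t$ points, and every tier present satisfies $F^t\le T$.

\subsection{Skeletons}
We begin with the replacement for one level of a range tree.
Fix an axis and let $x(p)$ be the coordinate of $p$ on it.

A \emph{skeleton} on a set $Y$ has two ingredients.
The first is a nested sequence of threshold sets $B_0\supseteq B_1\supseteq\cdots$, which consist of coordinates of points of $Y$ and are eventually empty.
The second is a sequence of maps $\rho_i:Y\to B_i\cup\{\infty\}$ with $x(p)\le\rho_0(p)\le\rho_1(p)\le\cdots$.
Define
\begin{align*}
\cell_i(b)&=\{p:\rho_i(p)=b\},\\
\link_i(x)&=\{p:\rho_i(p)\le x<\rho_{i+1}(p)\},\\
\rem(x)&=\{p:x(p)\le x<\rho_0(p)\}.
\end{align*}
The \emph{parts of scale $i$} are the sets $\cell_i(b)$ and $\link_i(b)$ for $b\in B_i$.
For an arbitrary $x$, the set $\link_i(x)$ equals $\link_i(b)$ for the largest $b\le x$ in $B_i$, and is empty if there is no such $b$.
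Every prefix splits into disjoint sets as
\begin{equation}\label{eq:prefix}
\{p\in Y:x(p)\le x\}=\rem(x)\sqcup\link_0(x)\sqcup\link_1(x)\sqcup\cdots.
\end{equation}
Queries use only links. Cells are kept for the sake of future merges.

We call this a \emph{$(g,v)$-skeleton} if $|B_i|\le|Y|/(2^ig)$ for all $i$, every part of scale $i$ has at most $2^iv$ points, and every remainder $\rem(x)$ has at most $v$ points.
A set that is held explicitly has a $(u,u)$-skeleton: let $B_i$ contain every $(2^iu)$th coordinate in sorted order, and let $\rho_i$ round up to $B_i$.

\begin{lemma}\label{lem:merge}
Let $Y$ be a disjoint union of at most $f$ sets, each with a $(g,v)$-skeleton.
Then $Y$ has an $(Fg/4,(f+F)v)$-skeleton in which every part is a disjoint union of at most $f+F$ old parts of the same scale.
The new thresholds and these unions are determined by the old thresholds.
\end{lemma}
\begin{proof}
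Let $A_i$ be the union of the old threshold sets of scale $i$, and let $S_i$ contain every $F$th element of $A_i$ in sorted order.
Put $S_{-1}=\emptyset$ and
\[
B'_i=\bigcup_{l\ge i-1}S_l.
\]
These sets are nested, and $|B'_i|\le\sum_{l\ge i-1}|Y|/(2^lgF)=4|Y|/(2^igF)$.
Let $\rho'_i(p)$ be $\rho_i(p)$ rounded up to $B'_i\cup\{\infty\}$.
Nestedness gives $\rho'_i\le\rho'_{i+1}$.

Both $B'_i$ and $B'_{i+1}$ contain $S_i$, and an interval that avoids $S_i$ contains fewer than $F$ elements of $A_i$.
It follows that a new cell is a union of at most $F$ old cells.

For a given $x$, let $b_i$ be the largest element of $B'_i$ that is at most $x$, or $-\infty$ if there is none.
Then $\rho'_i(p)\le x$ exactly when $\rho_i(p)\le b_i$. Therefore
\[
\link'_i(x)=\{p:\rho_i(p)\le b_{i+1}<\rho_{i+1}(p)\}\ \sqcup\ \{p:b_{i+1}<\rho_i(p)\le b_i\}.
\]
The first set consists of at most one link from each old skeleton.
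The second consists of fewer than $F$ old cells, because $(b_{i+1},x]$ avoids $S_i$.

Finally, $\rem'(x)$ is contained in the union of the old remainders at $x$ and the set $\{p:b_0<\rho_0(p)\le x\}$.
The latter consists of fewer than $F$ old cells of scale $0$.
The size bounds follow.
\end{proof}

\subsection{Indexes}
Each point independently belongs to a \emph{guide} set $\Gamma_0$ with probability $1/u$.
Each point of $\Gamma_t$ independently stays in $\Gamma_{t+1}$ with probability $1/F$.
These choices are independent of the labels.

For $e\ge2$, an \emph{$e$-dimensional index} on $Y$ is a skeleton on $Y$ for axis $e$, together with an $(e-1)$-dimensional index on each of its parts.
A \emph{$1$-dimensional index} of tier $t$ on $Y$ is an integer valued step function $\phi_Y$ on axis $1$.
It starts at $0$ and jumps only at points of $Y\cap\Gamma_t$.
The ledger holds $d$-dimensional indexes.

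At tier $0$ the points are available, so we use the explicit $(u,u)$-skeletons throughout.
The sets that carry $1$-dimensional indexes at tier $0$ are called \emph{original}.
For each original set $Y$, draw an independent uniform $\theta_Y\in[0,1)$.
At each $a\in Y\cap\Gamma_0$, set
\[
\phi_Y(a_1)=\left\lfloor\frac{\sigma(\{p\in Y:p_1\le a_1\})}{\sqrt u}+\theta_Y\right\rfloor,
\]
where $p_1$ and $a_1$ denote first coordinates.
Thus $\sqrt u\,\phi_Y(a_1)$ is an unbiased rounding of the label sum, with error at most $\sqrt u$.

To merge $F$ indexes, apply Lemma~\ref{lem:merge} on axis $d$.
Each new part is a union of old parts, and we merge their indexes recursively.
The number of sets being merged grows by at most $F$ per axis, so it never exceeds $dF$.
When we reach a set $Y=Y_1\sqcup Y_2\sqcup\cdots$ on axis $1$, we put $\phi_Y(a_1)=\sum_l\phi_{Y_l}(a_1)$ at each point $a$ of $Y$ in the new guide.

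By induction, at tier $t$:
\begin{itemize}
\item every skeleton is a $(u(F/4)^t,\ u(dF)^t)$-skeleton;
\item every set that carries a $1$-dimensional index is a disjoint union of at most $(dF)^t$ original sets.
\end{itemize}
The skeletons depend on neither the labels nor the guides.
Each has at most $3L$ nonempty scales, because $|Y|\le k^2$.

To answer a query $q$, apply \eqref{eq:prefix} on axis $d$, ignore the remainder, and recurse into the links.
This ends in at most $(3L)^{d-1}$ disjoint sets $Y$ and ignores at most $d(3L)^{d-2}$ remainders.
The index returns $\sqrt u\sum_Y\phi_Y(q_1)$, and $\tilde\sigma(q)$ is the sum of these answers over all indexes in the ledger.

\subsection{Space}
\begin{lemma}\label{lem:space}
With high probability, every index of tier $t$ that the ledger creates can be stored in $O(K^ts+L)$ words.
\end{lemma}
\begin{proof}
Fix an index of tier $t$ and put $\beta=(4d)^{(d-1)t}s$.
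Among the sets that carry an $e$-dimensional index within it, let $\nu_e$ be their number and $\mu_e$ their total size.
A skeleton on $Y$ has at most $4^{t+1}|Y|/(uF^t)$ parts, and their total size is at most $6L(4d)^t|Y|$.
Starting from $\mu_d=sF^t$ and using $u=L^{d-2}$, we obtain
\[
\frac{\mu_e}{uF^t}=O(\beta L^{2-e}),\qquad \nu_e=O(\beta L^{1-e})\qquad(e<d).
\]
Only $k^{O(1)}$ sets are ever created.
By a Chernoff bound, with high probability each of them satisfies $|Y\cap\Gamma_t|=O(|Y|/(uF^t)+L)$.
Let $\gamma_e$ be the sum of $|Y\cap\Gamma_t|$ over the sets counted by $\nu_e$.
Then $\gamma_e=O(\beta L^{2-e})$ for $e<d$, and $\gamma_d=O(\beta L^{2-d}+L)$.

The index is stored in three pieces.

\emph{Coordinates.}
We store all thresholds, $O(1)$ pointers for each part, and one sorted list of the first coordinates of the guide points.
This takes $O(\beta+L)$ words.

\emph{Memberships.}
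The maps $\rho_i$ are stored only for guide points, from the largest scale down.
Given $\rho_{i+1}(p)$, the value $\rho_i(p)$ is determined by the number of thresholds of $B_i$ in $[\rho_i(p),\rho_{i+1}(p))$.
We write this number in unary. It equals the number of stored links of scale $i$ that contain $p$.
The total cost is $O(\sum_{e\ge2}(L\gamma_e+\gamma_{e-1}))=O(\beta L+L^2)$ bits.
These bits determine the guide points of every part, as a sublist of the sorted list.

\emph{Jumps.}
Let $V(Y)$ be the sum of the absolute jumps of $\phi_Y$.
Suppose first that $Y$ is original and has $r$ guide points, and condition on the guide.
The guide points cut $Y$ into consecutive groups $G_1,\ldots,G_r$, apart from the points above the last one.
Then
\[
V(Y)\le r+\frac1{\sqrt u}\sum_l|\sigma(G_l)|.
\]
The sum is the maximum of $\sum_l\pm\sigma(G_l)$ over $2^r$ sign patterns.
Hoeffding's inequality and a union bound show that it is $O(\sqrt{|Y|(r+L)})$ with high probability.
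Hence $V(Y)=O(|Y|/u+L)$.
Under merging, $V$ is subadditive, so at tier $t$ we have $V(Y)=O(|Y|/u+(dF)^tL)$.

A self-delimiting code stores a jump $\Delta$ in $O(1+\log(1+|\Delta|))=O(t+1+|\Delta|/F^t)$ bits.
All the jumps together therefore take
\[
O\left((t+1)\gamma_1+\frac{\mu_1}{uF^t}+d^tL\nu_1\right)=O\big((4d)^t\beta L\big)
\]
bits.
Packing $L$ bits into a word gives $O((4d)^t\beta+L)=O(K^ts+L)$ words in all.
\end{proof}

If an index would exceed this bound, the ledger aborts, frees its memory and answers $0$ from then on.
Building or merging needs no further memory.
Any threshold, membership or jump can be recovered from the packed input by scans that use $O(1)$ words, and the recursion has depth $d$.
There are at most $F$ indexes per tier, and $K^t=F^{t/10}\le T^{1/10}$.
The space bound of Lemma~\ref{lem:ledger} follows.

\subsection{Error}
We analyze the ledger as if it never aborted, and add the probability of aborting at the end.

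Fix $q$ and an index of tier $t$.
Unfolding the definition of $\phi$ shows that its answer is the label sum of a subset of its points below $q$, plus the rounding errors of at most $(dF)^t(3L)^{d-1}$ distinct original sets.
Call a point below $q$ \emph{missed} if it is outside this subset.
Which points are missed depends on the guides but not on the labels or the offsets $\theta_Y$.

\begin{lemma}\label{lem:missed}
With high probability, an index of tier $t$ misses $O((dF)^tL^{2d-3})$ points.
\end{lemma}
\begin{proof}
The ignored remainders contain at most $d(3L)^{d-2}\cdot u(dF)^t$ points, which is within the bound.

The other missed points are found by the following process.
In each set $Y$ reached by the query, scan the points downward along axis $1$, starting from $q_1$, until a point $a\in\Gamma_t$ appears.
The points passed over are missed.
If such an $a$ exists and $t>0$, repeat the process in each of the sets that were merged to form $Y$, starting from $a_1$ and using $\Gamma_{t-1}$.
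There are at most $(dF)^{t-t'}(3L)^{d-1}$ scans at tier $t'$.

A scan examines only points whose guide status has not been examined before.
The one exception is its starting point, which is then known to be in the guide and ends the scan immediately.
So, given the past, the number $G$ of points passed in a scan of tier $t'$ is dominated by a geometric variable with success probability $\pi=1/(uF^{t'})$.
For $0<\tau\le\pi/4$,
\[
\E e^{\tau G}\le\frac{\pi}{1-(1-\pi)e^\tau}\le\frac1{1-2\tau/\pi}\le e^{4\tau/\pi}.
\]
Take $\tau=1/(4uF^t)$, and let $Z$ be the total number of points passed in all scans. Then
\[
\E e^{\tau Z}\le\exp\Big((3L)^{d-1}\sum_{t'\le t}d^{\,t-t'}\Big)\le\exp\big(2d^t(3L)^{d-1}\big).
\]
By Markov's inequality, $Z=O(uF^td^tL^{d-1})$ with high probability.
\end{proof}

Every tier satisfies $(dF)^t\le T^{11/10}$.
Summing over the indexes, with high probability the ledger misses $O(T^{11/10}L^{2d-3})$ points.
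Condition on guides for which this holds.

The error $\tilde\sigma(q)-\sigma(q)$ has two terms.
The first is minus the label sum of the missed points.
It is a sum of independent signs, one for each pair with exactly one missed point.
The second is a sum of $O(T^{11/10}L^{d-1})$ rounding errors.
Given the labels, these are independent, have mean zero and are bounded by $\sqrt u$.
For both terms, the sum of the squared bounds is $O(T^{11/10}L^{2d-3})$.
Hoeffding's inequality now completes the proof of Lemma~\ref{lem:ledger}.

\section{Unknown Stream Length and All Queries}
The decaying capacities have a second benefit.
A sketch that has seen only a small fraction of its $N$ points is itself small, so we can run many guesses of $N$ side by side.

\begin{theorem}\label{thm:single}
For $\eps^c\le\delta\le1/3$, the single query problem has a comparison based streaming algorithm that uses
$O\big(\eps^{-1}\log^{d-3/2}(1/\eps)\sqrt{\log(1/\delta)}\big)$ words.
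\end{theorem}
\begin{proof}
Assume $\eps\le1/2$.
For each power of two $N$, start a copy of the sketch of Section~\ref{sec:alg} at time $\lceil\eps N\rceil$ and discard it after time $N$.
Answer queries with the copy whose $N$ is the smallest with $N\ge n$.
This copy has ignored at most $2\eps n$ points.
Apply Theorem~\ref{thm:known} with $\lambda=\sqrt{\ln(2/\delta)}$ and $k=\Theta(\eps^{-1}\lambda\log^{d-3/2}(1/\eps))$.
The error is $O(\eps n)$ with probability at least $1-\delta$, and rescaling $\eps$ gives the required accuracy.

For the space, number the $O(L)$ live copies $i=0,1,\ldots$ in order of $N$.
Depth $j$ of copy $i$ has received at most $k2^{j-i}$ points.
If $i>5j/4$ this is less than $k_j$, so that depth only buffers its points, and all such copies together hold $O(k2^{-j/4})$ points there.
Each of the $O(j+1)$ other copies uses $O(k2^{-j/8}+L^2)$ words at depth $j$.
Summing over $j$, and adding $O(1)$ words per copy and depth, gives $O(k)$.
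\end{proof}

\begin{theorem}\label{thm:all}
For $\delta=\eps^c$, the all queries problem has a comparison based streaming algorithm that uses $O(\eps^{-1}\log^{d-1}(1/\eps))$ words.
\end{theorem}
\begin{proof}
Use the same copies, and consider the one that answers. We may assume $N>k$.
On each axis mark $\pm\infty$ and every $(N/k)$th coordinate of its input.
Any query lies between two points of the resulting grid whose ranks differ by at most $dN/k$.
Both $R$ and $R_0$ are monotone.
Hoeffding's inequality and a union bound over the $O(k^d)$ grid points therefore give $\sup_q|R_0(q)-R(q)|=O(\sqrt L\,N/k)$ with high probability.

Now condition on the output of the sampler, which has at most $k^2$ points.
The values $\tilde R(q)$ and $R_0(q)$ depend only on the position of $q$ among the sampled coordinates, so there are at most $(k^2+1)^d$ distinct queries.
Apply the second part of Theorem~\ref{thm:known} with $\lambda=\Theta(\sqrt L)$ and with $c$ increased by $2d+1$.
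A union bound shows that all errors are $O(L^{d-1}N/k)$, except with probability $O(k^{-c-1})$.
It remains to take $k=\Theta(\eps^{-1}\log^{d-1}(1/\eps))$.
\end{proof}

For $d=2$ and a grid of side polynomial in $1/\eps$, this is $O(\eps^{-1}\log^2(1/\eps))$ bits, which matches the static lower bound of \cite{WY}.

\section{Tightness of Our Result}
The lower bounds come from one statement about compressing random points.
Entropy and information are measured in nats, and $\|\cdot\|_2$ is the norm of $L_2([0,1]^d)$.

\begin{lemma}\label{lem:rate}
There is a constant $c_0>0$ such that the following holds whenever $m=64^\ell$ is large enough.
Let $R$ be the rank function of $m$ independent uniform points in $[0,1]^d$.
Let $M$ be a discrete random variable, depending on the points in any way, with $H(M)\le c_0m\ln m$.
If $\hat R\in L_2([0,1]^d)$ is determined by $M$, then
\[
\E\|R-\hat R\|_2^2\ge c_0\ln^{2d-3}m.
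\]
\end{lemma}
\begin{proof}
Write point $p$ as $(x_p,z_p)$ with $x_p\in[0,1]$ and $z_p\in[0,1]^{d-1}$, and expand $x_p$ in base $64$.
Let $\mathcal G_i$ consist of all the $z_p$ and the first $i$ digits of all the $x_p$.
Let $I_i$ be the mutual information between $M$ and the vector of $(i+1)$st digits, conditioned on $\mathcal G_i$.
The chain rule gives $\sum_iI_i\le H(M)$.
Hence, for small $c_0$, at least $\ell/4$ of the levels $0\le i<\ell/2$ satisfy
\begin{equation}\label{eq:good}
I_i\le\frac{m}{25\cdot4^d}.
\end{equation}
We show that each such level contributes $\Omega(\ln^{2d-4}m)$ to the squared error.

\emph{Test functions.}
Fix a level $i$ and let $r=m/64^i\ge\sqrt m$.
Let $\Xi$ consist of $r$ vectors $\xi$ of $d-1$ positive integers with the smallest products $\prod_j\xi_j$.
The number of such vectors with product at most $y$ is $\Theta(y\ln^{d-2}y)$. So
\begin{equation}\label{eq:cross}
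\prod_j\xi_j=O(r/\ln^{d-2}m)\qquad\text{for all }\xi\in\Xi.
\end{equation}
Split $[0,1)$ into $64^i$ equal intervals $\Delta$.
Let $h_\Delta$ equal $-|\Delta|^{-1/2}$ on the left half of $\Delta$, $+|\Delta|^{-1/2}$ on its right half, and $0$ elsewhere.
The functions
\[
g_{\Delta,\xi}(x,z)=h_\Delta(x)\prod_j\sqrt2\cos(\pi\xi_jz_j)
\]
are orthonormal, also across different levels.

Put $f_\xi(z)=\prod_j\sqrt2\sin(\pi\xi_jz_j)$. These functions are orthonormal too.
Let $v_p$ be the fractional part of $64^ix_p$, and let $\Lambda_p=\min\{v_p,1-v_p\}$.
Integrating the contribution of each point gives
\[
\langle R,g_{\Delta,\xi}\rangle=\frac{|\Delta|^{1/2}}{\prod_j(-\pi\xi_j)}\sum_{p:\,x_p\in\Delta}\Lambda_p\,f_\xi(z_p).
\]
The sum is entry $(\Delta,\xi)$ of the vector $A\Lambda$, where $A$ is the matrix with entries $\mathbf 1[x_p\in\Delta]\,f_\xi(z_p)$.
This matrix is determined by $\mathcal G_i$.
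Let $\hat a$ be the vector of coefficients of $\hat R$, rescaled in the same way.
By \eqref{eq:cross}, the contribution of level $i$ to Bessel's inequality for $R-\hat R$ is at least
\begin{equation}\label{eq:level}
\Omega\left(\frac{\ln^{2d-4}m}{mr}\right)\|A\Lambda-\hat a\|^2,
\end{equation}
where we used $|\Delta|=r/m$. It remains to prove that $\E\|A\Lambda-\hat a\|^2=\Omega(mr)$.

\emph{Removing large singular values.}
We have $\E\|A\|_F^2=mr$.
Each diagonal entry of $A^{\mathsf T}A$ is at most $2^{d-1}r$.
An off-diagonal entry has second moment $(r/m)\cdot r$, because two points share an interval with probability $r/m$ and the $f_\xi$ are orthonormal.
Thus
\[
\E\|A^{\mathsf T}A\|_F^2\le(4^{d-1}+1)mr^2\le\tfrac124^dmr^2.
\]
Let $Q$ project onto the left singular vectors of $A$ whose squared singular values are at most $4^dr$.
The other squared singular values sum to at most $\|A^{\mathsf T}A\|_F^2/(4^dr)$. Therefore
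\begin{equation}\label{eq:Q}
\|QA\|_{\rm op}^2\le4^dr,\qquad mr/2\le\E\|QA\|_F^2\le mr.
\end{equation}

\emph{The next digit.}
Write $\Lambda_p=\frac14+\alpha_p+\zeta_p$, where $\frac14+\alpha_p$ is the conditional mean of $\Lambda_p$ given digit $i+1$ of $x_p$.
The pairs $(\alpha_p,\zeta_p)$ have mean zero and are independent of each other and of $\mathcal G_i$.
Also $|\alpha_p|\le1/4$ and $|\zeta_p|\le1/64$.
Since $\Lambda_p$ has variance $1/48$, the variance of $\alpha_p$ is at least $1/48-64^{-2}>1/50$.
By \eqref{eq:Q},
\[
\E\|QA\alpha\|^2\ge mr/100,\qquad \E\|QA\zeta\|^2\le mr/64^2.
\]
Let $\bar\alpha=\E[\alpha\mid\mathcal G_i,M]$.
By Pinsker's inequality, $\E\bar\alpha_p^2$ is at most $1/8$ of the information that $M$ has about digit $i+1$ of $x_p$, given $\mathcal G_i$.
These digits are independent given $\mathcal G_i$, so their informations sum to at most $I_i$.
Together with \eqref{eq:good} and \eqref{eq:Q}, this gives
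\[
\E\|QA\bar\alpha\|^2\le4^dr\cdot I_i/8\le mr/200.
\]
The vector $b=Q(\hat a-\frac14A\mathbf 1)$ is determined by $\mathcal G_i$ and $M$, and $QA\bar\alpha$ is the best predictor of $QA\alpha$ with that property. So
\[
\E\|QA\alpha-b\|^2\ge\E\|QA\alpha\|^2-\E\|QA\bar\alpha\|^2\ge mr/200.
\]
Finally, $Q(A\Lambda-\hat a)=(QA\alpha-b)+QA\zeta$, and the triangle inequality yields
\[
\big(\E\|A\Lambda-\hat a\|^2\big)^{1/2}\ge\Big(\frac1{\sqrt{200}}-\frac1{64}\Big)\sqrt{mr}\ge\frac{\sqrt{mr}}{20}.
\]
Substituting in \eqref{eq:level} and summing over the $\ell/4$ levels proves the lemma, after decreasing $c_0$ if necessary.
\end{proof}

A data structure for the single query problem may be wildly wrong when it fails, so it does not directly give a small mean squared error.
We use our own sketch to limit the damage.

\begin{theorem}\label{thm:lower}
Any randomized data structure that solves the single query problem with $\delta=1/3$ needs $\Omega(\eps^{-1}\log^{d-1/2}(1/\eps))$ bits in the worst case.
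This holds even for static inputs of at most $\eps^{-2}$ points on a grid of side at most $\eps^{-8}$.
\end{theorem}
\begin{proof}
Let $m$ be the largest power of $64$ with $\eps m\le\sqrt{c_0}\,D/4$, where $D=\ln^{d-3/2}m$.
Then $m=\Theta(\eps^{-1}\log^{d-3/2}(1/\eps))$.
Draw $m$ uniform points and round them up to a grid of side $m^4$.
This changes the rank function only on a set of measure at most $dm^{-3}$, and hence by $o(1)$ in $L_2$.
Below, errors are measured against the rounded points.

Run the sketch of Theorem~\ref{thm:known} with $N=m$, $c=4$ and $k=\gamma m$, clipping its answers to $[0,m]$.
For a small enough constant power of two $\gamma$, its state has entropy at most $\frac12c_0m\ln m$.
Integrating the tail bound shows that its error $e(q)$ satisfies $\E e(q)^4\le(\kappa D)^4$ for a constant $\kappa$.

Suppose the given data structure uses $s$ bits.
Take the median answer of a constant number of independent copies, so that the failure probability drops to a small constant $\rho$.
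Define $\hat R(q)$ to be this median, clipped to within $aD$ of the answer of our sketch.
If $|e(q)|\le aD$, the clipping interval contains the true rank. The error is then at most $\eps m$ when the median succeeds, and at most $2aD$ in any case.
If $|e(q)|>aD$, the error is at most $2|e(q)|$.
So the mean squared error at every $q$ is at most
\[
(\eps m)^2+4\rho a^2D^2+4\kappa^4D^2/a^2.
\]
Choosing $a$ large and then $\rho$ small makes this at most $c_0D^2/2$.

Fix all the coins so that the bound still holds on average over the points and over $q$.
Let $M$ consist of the states of our sketch and of the copies.
Then $\E\|R-\hat R\|_2^2<c_0D^2$ for large $m$, even against the unrounded points.
Lemma~\ref{lem:rate} forces $H(M)>c_0m\ln m$.
Since $H(M)\le\frac12c_0m\ln m+O(s)$, we conclude that $s=\Omega(m\ln m)$.
\end{proof}

\subsection{Metric Entropy and the Brownian Sheet}
Let $\mathcal N(S,\eps)$ denote the least number of balls of radius $\eps$ that cover a set $S$ in a normed space.

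\begin{theorem}\label{thm:entropy}
In $L_2([0,1]^d)$, for every $d\ge2$, $\ \ln\mathcal N(\mathcal F_d,\eps)=\Theta(\eps^{-1}\log^{d-1/2}(1/\eps))$.
\end{theorem}
\begin{proof}
The upper bound is from \cite{BGL}.
For the lower bound, choose $m$ as in the proof of Theorem~\ref{thm:lower}.
Given a cover, let $M$ be the first ball that contains $R/m$, and let $\hat R$ be $m$ times its center.
Then $\|R-\hat R\|_2^2\le(\eps m)^2<c_0\ln^{2d-3}m$.
By Lemma~\ref{lem:rate}, $\ln\mathcal N(\mathcal F_d,\eps)\ge H(M)>c_0m\ln m$.
\end{proof}

The passage to small ball probabilities follows \cite{BGL} and uses two published results.
\begin{itemize}
\item \emph{Duality of entropy} \cite{AMS}.
There are universal constants $a,b$ with the following property.
Let $V$ be a compact operator from a Hilbert space to a Banach space, and let $\mathcal K$ and $\mathcal K^*$ be the images of the unit balls under $V$ and its adjoint.
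Then $\ln\mathcal N(\mathcal K^*,a\eta)\le b\ln\mathcal N(\mathcal K,\eta)$ for all $\eta>0$.
\item \emph{The Kuelbs--Li inequality} \cite{KuLi}.
Let $W$ be a centered Gaussian vector in a separable Banach space, and let $\mathcal K$ be the unit ball of its Cameron--Martin space.
Then $\ln\mathcal N(\mathcal K,2\eps/\lambda)\le\lambda^2/2-\ln\Pr[\|W\|\le\eps]$ for all $\lambda,\eps>0$.
\end{itemize}

\begin{corollary}
For every $d\ge2$, the Brownian sheet on $[0,1]^d$ satisfies
\[
\psi(\eps)=\Theta\big(\eps^{-2}\log^{2d-1}(1/\eps)\big)\qquad\text{as }\eps\to0.
\]
\end{corollary}
\begin{proof}
The upper bound is from \cite{DKLL}.
Define $V:L_2([0,1]^d)\to C([0,1]^d)$ by $Vf(t)=\int_{[0,t]}f$.
The image $\mathcal K$ of the unit ball is the Cameron--Martin ball of the sheet.
The adjoint maps a measure $\mu$ to the function $t\mapsto\mu([t,\mathbf 1])$, so $\mathcal K^*$ contains a reflected copy of $\mathcal F_d$.
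Theorem~\ref{thm:entropy} and duality give $\ln\mathcal N(\mathcal K,\eta)=\Omega(\eta^{-1}\log^{d-1/2}(1/\eta))$ in the supremum norm.

Apply the Kuelbs--Li inequality with $\lambda=\sqrt{\psi(\eps)}$, which is at least $2$ for small $\eps$.
We obtain
\[
\tfrac32\psi(\eps)=\Omega\big(\sqrt{\psi(\eps)}\ \eps^{-1}\log^{d-1/2}(1/\eps)\big),
\]
which is the claimed lower bound.
\end{proof}

\section{Discussion}
Theorems~\ref{thm:single} and~\ref{thm:lower} agree up to a constant for the single query problem with constant $\delta$, in every fixed dimension.
The agreement is for words of $\Theta(\log(1/\eps))$ bits.
Our bound is therefore the best one that depends on $\eps$ alone, but fewer words might suffice when words are much longer.
For the all queries problem the bound is tight in the plane, and a gap of $\sqrt{\log(1/\eps)}$ remains for $d\ge3$.

Lemma~\ref{lem:rate} concerns typical point sets.
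It settles the small ball problem in its probabilistic and $L_2$ entropy forms.
It does not prove the stronger small ball inequality for arbitrary Haar sums studied in \cite{BL,BLV}.

\end{document}
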